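\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand\P{\mathbb P}
\newcommand\CC{\mathbb C}
\newcommand\EE{\mathbb E}
\newcommand\cO{\mathcal O}
\newcommand\cI{\mathcal I}
\newcommand\cF{\mathcal F}
\newcommand\cK{\mathcal K}
\newcommand\cG{\mathcal G}
\newcommand\fc{\mathfrak c}
\newcommand\fm{\mathfrak m}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the postulation of general projections of an arbitrary curve}
\author{Claude}
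\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C$ be a smooth complex curve of genus $g$, embedded by a complete linear series of degree $d\ge(2+\eps)g$. We show that its general projection to $\P^3$ has maximal rank as soon as $d$ exceeds a constant depending only on $\eps>0$. Neither the curve nor the linear series is assumed to be general. This proves Hartshorne's projection conjecture in this range, and extends results of Hirschowitz on rational curves and of Ballico and Ellia on curves of fixed genus.

\medskip\noindent
\textbf{Keywords} postulation, maximal rank, general projections, Horace method

\noindent
\textbf{Mathematics Subject Classification (2020)} 14H50, 14N05, 13D40, 32A36
\end{abstract}

\section{Introduction}

We work over $\CC$. The postulation problem for a space curve asks how many surfaces of each degree contain it. The simplest possible answer has a name.

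\begin{definition}[Maximal rank]
A curve $\Gamma\subset\P^3$ has \emph{maximal rank} if for every $n\ge1$ the restriction map
$H^0(\cO_{\P^3}(n))\to H^0(\cO_\Gamma(n))$ is injective or surjective.
\end{definition}

General unions of lines have maximal rank by a theorem of Hartshorne and Hirschowitz \cite{HH}. So do general rational curves, by Hirschowitz \cite{Hir}, and general nonspecial curves, by Ballico and Ellia \cite{BE85b}. Larson \cite{Lar} proved the corresponding statement for general Brill--Noether curves in every projective space. In positive genus these results concern curves with general moduli.

Hartshorne's \emph{projection conjecture} \cite{Har} concerns a given curve. It predicts maximal rank for the general projection to $\P^3$ of a smooth projectively normal curve. Some restriction is necessary, even in large degree. For example, a complete intersection $C$ of type $(2,2,a)$ in $\P^4$ with $a\ge5$ projects into a quartic surface, although $h^0(\cO_C(4))=41>35$. A natural setting is that of complete series of degree $d\ge 2g+1$, where projective normality holds by Castelnuovo's theorem.

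Ballico and Ellia \cite{BE85a,BE87} studied the conjecture for general curves, and for curves of fixed genus embedded in sufficiently large degree. As far as we know, no degree bound linear in the genus was available for arbitrary curves. We obtain one whose slope is arbitrarily close to Castelnuovo's.

\begin{mainthm}
For every $\eps>0$ there is a constant $d(\eps)$ with the following property. Let $C$ be any smooth connected projective curve, of any genus $g$, and let $L$ be any line bundle on $C$ of degree
$$d\ge\max\{(2+\eps)g,\ d(\eps)\}.$$
Then the general projection to $\P^3$ of the curve $C\subset\P^{d-g}$ embedded by $|L|$ has maximal rank.
\end{mainthm}

Thus the projected curve has Hilbert function $\min\{\binom{n+3}3,\,nd+1-g\}$ for $n\ge1$. The two terms cross at $n=\sqrt{6d}+O(1)$. In the whole range $d\ge2g+1$ we prove this formula away from the crossing.

\begin{theorem}[Asymptotic maximal rank]\label{thm:asym}
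For every $\eta>0$ there is a constant $d'(\eta)$ such that, if $d\ge\max\{2g+1,d'(\eta)\}$, the restriction map of the general projection is injective for $n\le(1-\eta)\sqrt{6d}$ and surjective for $n\ge(1+\eta)\sqrt{6d}$.
\end{theorem}

To prove the Main Theorem we degenerate the projection to a projection of smaller degree with a rational tail attached, as in \cite{BE83}. We then shorten the tail by the Horace method on a quadric \cite{Hir,HH}. Nodes carrying embedded points control the numerical balance. Nodes of curves inside the quadric move conditions to the residual system; compare \cite{HH,BEF}. Nodes whose branches are transversal to the quadric move conditions to the trace. The latter device appears in the sundials of \cite{CCG} and in the zig-zags of Bauer, Di Rocco, Schmitz, Szemberg and Szpond \cite{BDSSS}, and we use a variant of these chains of lines.

Since $C$ itself cannot be degenerated, the induction ends at a curve of genus $g$ and of almost the original degree. Theorem~\ref{thm:asym} supplies this base case. For its proof we show that the conductor of the coordinate ring is almost stable under differentiation, and then estimate its size by a density argument in the spirit of Landau \cite{Lan}.

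\section{Preliminaries and auxiliary results}\label{sec:prelim}

In this section and the next, $L$ has degree $d\ge\max\{2g+1,5\}$. Put
$$S=\CC[X_0,\dots,X_3],\qquad B=\bigoplus_{n\ge0}H^0(C,L^n).$$
A quadruple $x=(x_0,\dots,x_3)\in B_1^4$ defines maps $\mu_n:S_n\to B_n$, $F\mapsto F(x)$. We take $x$ very general. Then it defines an embedding $f:C\to\P^3$, and every $\mu_n$ has constant rank near $x$. Let $I$ be the kernel and $A$ the image of $S\to B$.

\begin{lemma}\label{lem:gen}
We have $S_1B_n=B_{n+1}$ for all $n\ge1$. In particular, if $\mu_n$ is surjective for some $n\ge 1$, then so is $\mu_{n+1}$.
\end{lemma}

\begin{proof}
For $n\ge2$ this is the base point free pencil trick, since $H^1(L^{n-1})=0$. For $n=1$ it suffices to find one suitable quadruple. Let $D$ be a general effective divisor of degree $d-g-1\ge g$. Then $H^1(\cO_C(D))=0$, and $L(-D)$ is a general line bundle of degree $g+1$, hence a nonspecial base point free pencil. If $x_0,x_1$ span $H^0(L(-D))$, the pencil trick gives $x_0B_1+x_1B_1=H^0(L^2(-D))$. If $x_2$ has no zero on $D$, then $x_2B_1$ maps onto $H^0(L^2|_D)$.
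\end{proof}

\begin{definition}[Conductor]
Let $J=\{G\in S: G(x)B\subset A\}$. The \emph{conductor} is $\fc=J/I\subset A$. It is an ideal of $B$.
\end{definition}

By Lemma~\ref{lem:gen}, a form $G$ lies in $J$ as soon as $G(x)B_1\subset A$. Write $\partial_l=\partial/\partial X_l$.

\begin{lemma}\label{lem:diff}
For every $l$ we have $\partial_lI\subset J$ and $S_7\cdot\partial_lJ\subset J$.
\end{lemma}

\begin{proof}
The first inclusion is a Terracini-type argument. Let $F\in I_n$ and $s\in B_1$, and replace $x_l$ by $x_l+\tau s$. As $\mu_n$ has constant rank, $F$ extends to a family $F+\tau F_1+\cdots$ in its kernel. Hence $s\,\partial_lF(x)=-F_1(x)\in A$.

For the second inclusion we first show that multiplication $(B\otimes_SB)_8\to B_8$ is injective. By Lemma~\ref{lem:gen}, every element of the source comes from $B_4\otimes B_4$. The kernel of $B_4\otimes B_4\to B_8$ is $H^0(L^4\boxtimes L^4(-\Delta))$, where $\Delta\subset C\times C$ is the diagonal. Since $f$ is an embedding, the sections $x_i\otimes x_j-x_j\otimes x_i$ generate $L\boxtimes L(-\Delta)$. So do three general linear combinations of them, and these give an exact Koszul complex
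$$0\to L\boxtimes L(2\Delta)\to L^2\boxtimes L^2(\Delta)^{\oplus3}\to(L^3\boxtimes L^3)^{\oplus3}\to L^4\boxtimes L^4(-\Delta)\to0 .$$
The K\"unneth formula and the vanishing of $H^1(L^4\otimes K_C^{-1})$ give
$$H^2(L\boxtimes L(2\Delta))=H^1(L^2\boxtimes L^2(\Delta))=0 .$$
Thus the last map is surjective on global sections. As $x_i\otimes x_j-x_j\otimes x_i$ is zero in $B\otimes_SB$, injectivity follows.

By the first inclusion, $\partial_l$ induces a map $\theta:\fc\to A/\fc\subset B/\fc$. It is $S$-linear by the Leibniz rule. For $G\in J$ the map $(s,t)\mapsto t\,\theta(sG(x))$ therefore factors through $B\otimes_SB$. Every $s\in B_8$ satisfies $s\otimes1=1\otimes s$, so that $s\,\theta(G(x))=\theta(sG(x))\in A/\fc$. This says that $B_8\,\partial_lG(x)\subset A$, and hence $S_7\,\partial_lG\subset J$.
\end{proof}

A failure of surjectivity therefore makes $S/J$ large in lower degrees.

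\begin{lemma}\label{lem:cubic}
Let $0\le i\le n$. If $\mu_{n+6i+1}$ is not surjective, then $\codim J_n\ge\binom{i+3}3$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gen} there is a nonzero functional $\psi$ on $S_{n+6i}$ which kills $J_{n+6i}$. Choose $H\in S_{7i}$ such that $\psi'=\psi(H\,\cdot\,)$ is nonzero on $S_{n-i}$. Lemma~\ref{lem:diff} and the Leibniz rule show inductively that $S_{7i}\,\partial^\alpha J\subset J$ for $|\alpha|=i$. So the functionals $\psi'\circ\partial^\alpha$ kill $J_n$. They are linearly independent, because the graded dual of $S$ is the ring of differential operators with constant coefficients, which is a domain.
\end{proof}

\begin{lemma}\label{lem:bundle}
Suppose that $\fc_n\ne0$ and $\dim\fc_{n+6}\le\dim\fc_n+Kd$. Then the evaluation map $J_n\otimes\cO_C\to L^n$ factors through a locally free quotient $\cF$ of $J_n\otimes\cO_C$ with
$$\rk\cF\le K,\qquad\deg\cF\le\dim\fc_n+Kd .$$
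\end{lemma}

\begin{proof}
Let $\cK$ and $L'$ be the kernel and the image of $\fc_n\otimes\cO_C\to L^n$. For $1\le j\le6$ we have $\dim\fc_n\le\dim\fc_nB_j\le\dim\fc_n+Kd$ and
$$q_j:=h^1(\cK\otimes L^j)=\deg L'+jd+1-g-\dim\fc_nB_j .$$
Let $\cK'\subset\cK$ be the part of the Harder--Narasimhan filtration with slopes $\ge-3d$. Put $\cG=\cK/\cK'$ and $\cF=(\fc_n\otimes\cO_C)/\cK'$.

For $j\le3$ we have $H^0(\cG\otimes L^j)=0$, hence $q_j=h^1(\cK'\otimes L^j)-\chi(\cG\otimes L^j)$. The first summand does not increase with $j$. Therefore $d\rk\cG\le q_2-q_3\le(K-1)d$, which bounds the rank.

Since $d>2g-2$, we have $H^1(\cK'\otimes L^4)=0$. It follows that
$$q_4=h^1(\cG\otimes L^4)\le h^1(\cG\otimes L^3)\le-\deg\cG .$$
Thus $\deg\cF=\deg L'+\deg\cG\le\deg L'-q_4\le\dim\fc_nB_4$.
\end{proof}

We also record two standard facts.

\begin{lemma}\label{lem:standard}
\begin{enumerate}
\item[\rm(a)] If $Y,Y'\subset\P^3$ are $r$-regular and $r'$-regular and $Y\cap Y'$ is finite, then $Y\cup Y'$ is $(r+r')$-regular.
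\item[\rm(b)] Every homogeneous ideal $\mathfrak a\subset S$ satisfies $\dim\mathfrak a_n-\dim\mathfrak a_{n-1}\ge(\dim\mathfrak a_n)^{2/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Resolve $\cI_Y$ by sums of $\cO(-r-i)$, $i\ge0$, see \cite[Section 1.8]{PAG}. Tensoring with $\cI_{Y'}$ gives a complex which is exact off a finite set. Hence $\cI_Y\otimes\cI_{Y'}$ is $(r+r')$-regular. Its map to $\cI_{Y\cup Y'}$ is an isomorphism off a finite set.

(b) We may assume that $\mathfrak a$ is monomial. Setting $X_0=1$ identifies its monomials of degree $n$ with a set $E_n\subset\mathbb N^3$, which contains $E_{n-1}$ and its three unit translates. On a line parallel to an axis, the last point of $E_n$ is not in $E_{n-1}$. So each of the three coordinate projections of $E_n$ has at most $\#E_n-\#E_{n-1}$ elements. By the Loomis--Whitney inequality \cite{LW}, the product of their sizes is at least $(\#E_n)^2$.
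\end{proof}

\section{Asymptotic postulation of a general projection}\label{sec:asym}

In this section we prove Theorem~\ref{thm:asym}. We consider an arbitrary sequence of pairs $(C,L)$ with $d\ge2g+1$ and $d\to\infty$. The symbols $O$ and $o$ refer to this sequence. Put $k=\sqrt{6d}$ and fix $0<\lambda<\lambda'$.

Points of projective space are represented by unit vectors. The Fubini--Study form $\omega$ is normalized so that a line has area $1$. Let $\sigma$ and $\tilde\sigma$ be the $U(4)$-invariant probability measures on $\P^3$ and on the variety $\Phi$ of pointed lines. An embedding $f$ lifts by its tangent lines to $\tilde f:C\to\Phi$, and $\nu=f^*\omega$ is a measure of mass $d$ on $C$.

\subsection{Equidistributed projections}

We use two known theorems. By Mumford \cite[Theorem 4.15]{Mum}, a smooth curve of genus $g\ge1$ embedded by a complete series of degree at least $2g+1$ is Chow stable. By Zhang \cite{Zha}, a Chow stable variety can be balanced by a linear change of coordinates. Together they give an embedding $\kappa:C\to\P^{d-g}$ by a basis of $B_1$ such that $\nu_0=\kappa^*\omega$ satisfies
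\begin{equation}\label{eq:balanced}
\int_C|\langle\kappa(p),v\rangle|^2\,d\nu_0(p)=\frac d{d-g+1}\le2\qquad\text{for all unit vectors }v.
\end{equation}
For $g=0$ the $SU(2)$-equivariant rational normal curve has this property. We project $\kappa$ by a Gaussian random matrix; compare \cite{SZ} for the equidistribution of random sections.

\begin{lemma}\label{lem:equi}
The very general quadruples $x$ can be chosen so that, with $w=d\nu/d\nu_0$,
\begin{enumerate}
\item[\rm(a)] $\tilde f_*\nu/d$ converges weakly to $\tilde\sigma$;
\item[\rm(b)] $\int w^2\,d\nu_0=O(d)$;
\item[\rm(c)] $\iint|\langle f(p),f(p')\rangle|^{2n}\,d\nu_0\,d\nu_0=O(d/k)$ for $n\ge\lambda k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x:\CC^{d-g+1}\to\CC^4$ have independent standard complex Gaussian entries. It is almost surely very general. Let $\kappa'(p)\perp\kappa(p)$ be a unit vector on the tangent line at $p$. Then $\xi=x\kappa(p)$ and $\xi'=x\kappa'(p)$ are independent standard Gaussian vectors. They determine $\tilde f(p)$, and $w(p)=|\xi\wedge\xi'|^2/|\xi|^4$. Hence $\EE w=1$ and $\EE w^2=2$. So (b) holds in expectation.

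For a fixed $v$, the Laplacian of $|\langle\kappa,v\rangle|^2$ in the metric $\nu_0$ is a nonzero constant times $|\langle\kappa',v\rangle|^2-|\langle\kappa,v\rangle|^2$. Thus \eqref{eq:balanced} also holds for $\kappa'$. The $2\times2$ matrix $M(p,p')$ of inner products of $\kappa(p),\kappa'(p)$ with $\kappa(p'),\kappa'(p')$ therefore satisfies $\int\|M(p,p')\|^2d\nu_0(p')\le8$.

Let $\phi$ be continuous on $\Phi$ with $|\phi|\le1$. By unitary invariance, $w(p)\phi(\tilde f(p))$ has mean $\int\phi\,d\tilde\sigma$. Gebelein's inequality \cite{Geb}, in its vector form, bounds the correlation of functions of two jointly Gaussian standard vectors by the norm of their cross-covariance matrix. So the values at $p$ and $p'$ have covariance at most $2\|M(p,p')\|$. The variance of $d^{-1}\int\phi\circ\tilde f\,d\nu$ is then at most $2\sqrt{8/d}$, and (a) holds in probability.

For (c) it suffices to take $n=\lceil\lambda k\rceil$. Put $s=(1-|\langle\kappa(p),\kappa(p')\rangle|^2)^{1/2}$, and let $\vartheta$ be the angle between $f(p)$ and $f(p')$. Given $\xi$, the component of $x\kappa(p')$ orthogonal to $\xi$ is $s$ times a standard Gaussian vector in $\CC^3$. It is independent of the component along $\xi$, whose unconditional sixth moment is bounded. Hence the probability that $\tan^2\vartheta\le\tau$ is $O(\tau^3/s^6)$, and
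$$\EE\cos^{2n}\vartheta=O\big(\min\{1,(ns^2)^{-3}\}\big).$$
Fix $p$. By \eqref{eq:balanced} we have $\nu_0\{p':s\le\frac12\}\le\frac83$. On this ball the Fubini--Study metric and the Euclidean metric of the affine chart centred at $\kappa(p)$ agree up to absolute constants. Lelong's monotonicity of the area of analytic curves gives $\nu_0\{p':s\le r\}=O(r^2)$ for $r\le\frac12$. So the double integral has expectation $O(d/n+d^2/n^3)=O(d/k)$.

By Markov's inequality, the three properties can be achieved simultaneously.
\end{proof}

\subsection{The density of the conductor}

\begin{proposition}\label{prop:density}
With $x$ as in Lemma~\ref{lem:equi}, there are integers $n\in[\lambda k,\lambda'k]$ such that
$$\frac{\dim\fc_n}{nd}\ge\frac{\dim J_n}{\dim S_n}-o(1).$$
\end{proposition}

\begin{proof}
In this range $\dim J_n=O(k^3)$. By the pigeonhole principle we can choose $n$ with
\begin{equation}\label{eq:slow}
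\dim J_{n+6}\le\dim J_n+Kd,
\end{equation}
where $K$ depends only on $\lambda,\lambda'$. The same inequality then holds for $\fc$.

Give $S_n$ the $U(4)$-invariant inner product for which evaluation at a unit vector $q$ is represented by a unit vector $e_q$. Then $|\langle e_q,e_{q'}\rangle|=|\langle q,q'\rangle|^n$. Let $P$ be the orthogonal projection onto $J_n$, and put
$$u(q)=\langle Pe_q,e_q\rangle=\sup\{|G(q)|^2:G\in J_n,\ \|G\|\le1\}.$$
We have $0\le u\le1$ and $\int u\,d\sigma=\dim J_n/\dim S_n$. We also write $u$ for $u\circ f$. It suffices to prove
\begin{equation}\label{eq:two}
\frac1d\int_Cu\,d\nu=\int u\,d\sigma+o(1)
\qquad\text{and}\qquad
\dim\fc_n\ge n\int_Cu\,d\nu-o(nd).
\end{equation}

\paragraph{Step 1: the first estimate.}
Let $\Xi\in\mathfrak u(4)$ have operator norm at most $r$, and let $\gamma=\exp\Xi$. On $S_n$ the element $\Xi$ acts as a skew-Hermitian combination of the $X_i\partial_j$, with norm at most $nr$. By Lemma~\ref{lem:diff} we have $X_0^6(J_n+\Xi J_n)\subset J_{n+6}$. So $(1-P)\Xi P$ has rank at most $Kd$, by \eqref{eq:slow}. The Hilbert--Schmidt and trace norms of $D_\gamma=\gamma P\gamma^{-1}-P$ thus satisfy
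$$\|D_\gamma\|_2^2\le\|D_\gamma\|_1\le\|[\Xi,P]\|_1\le2Krnd .$$
The positive operator $T=\int e_{f(p)}e_{f(p)}^*\,d\nu_0$ has $\|T\|_2^2=O(d/n)$ by Lemma~\ref{lem:equi}(c). For the translate $u_\gamma$ of $u$ we obtain
$$\int_C|u_\gamma-u|\,d\nu_0\le\tr(|D_\gamma|T)=O(r^{1/2}d).$$
Lemma~\ref{lem:equi}(b) and the Cauchy--Schwarz inequality give $\int_C|u_\gamma-u|\,d\nu=O(r^{1/4}d)$.

Average $u_\gamma$ against a fixed smooth probability density on $U(4)$ supported on such elements $\gamma$. The averages $\bar u$ have the same $\sigma$-integral as $u$. For fixed $r$ they are bounded and equicontinuous, so Lemma~\ref{lem:equi}(a) gives $d^{-1}\int_C\bar u\,d\nu=\int u\,d\sigma+o(1)$. Letting $r\to0$ proves the first estimate in \eqref{eq:two}.

\paragraph{Step 2: small discs on $C$.}
Fix $0<\eps<\frac12$. Let $z_j=x_j/x_0$ for $j=1,2,3$, and let $m$ be the pull-back of Lebesgue measure by $z_1$. Choose a compact set $\Phi_0\subset\Phi$ whose interior has measure greater than $1-\eps$, on which $X_0\ne0$ at the point and $X_1/X_0$ is nonconstant on the line. There is a constant $c_1$, depending only on $\Phi_0$, such that $|z_j|\le c_1$ and $\nu\le c_1m$ on $\tilde f^{-1}(\Phi_0)$.

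Let $\Sigma$ be the ramification divisor of $z_1$ plus the points where some $z_j$ equals $0$, $1$ or $\infty$. Its degree is at most $12d$. Denote by $U_p$ the component through $p$ of the preimage under $z_1$ of the disc with centre $z_1(p)$ and radius $r$. Call $p$ \emph{good} if $\tilde f(p)\in\Phi_0$ and $U_p\cap\Sigma=\emptyset$.

By the Riemann--Hurwitz formula, a component with $e$ sheets which meets $\Sigma$ contains at least $\max\{1,e-1\}\ge e/2$ points of $\Sigma$, counted with multiplicity. Integrating over the centre gives $m\{p:U_p\cap\Sigma\neq\emptyset\}\le24\pi r^2d$. We fix $r=r(\eps)$ so small that, for large $d$, the good points carry all but $2\eps d$ of the measure $\nu$.

If $p$ is good, then $z_1$ is a coordinate on $U_p$, and the $z_j$ omit $0,1,\infty$ there. By Schottky's theorem, the $z_j$ and their first two derivatives are bounded in terms of $\eps$ on the concentric disc of radius $r/4$.

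Now fix $R\ge1$. For $y\in\CC$ let $\mathcal D_y$ be the set of those components $\Delta$ of $\{|z_1-y|\le R/\sqrt n\}$ which contain a good point. For large $d$ they are discs. There are at most $d$ of them, and there are none if $|y|>c_1+1$. We claim that, uniformly in $\Delta$,
\begin{equation}\label{eq:disc}
n\int_\Delta|G\circ f|^2\,d\nu\le(1+o(1))\|G\|^2\qquad\text{for all }G\in S_n .
\end{equation}
Indeed, on $\Delta$ the map $f$ is within $O(1/n)$ of its affine tangent map $\ell$ at the centre. So $\|e_{f(p)}-e_{\ell(p)}\|=O(n^{-1/2})$ for suitable phases. The two area forms have ratio $1+o(1)$, and $n\nu(\Delta)=O(1)$. The claim follows, because the integral of $|G|^2\omega$ over a whole line is at most $\|G\|^2/(n+1)$.

\paragraph{Step 3: the second estimate.}
If $\fc_n=0$, then $u$ vanishes on $C$ and there is nothing to prove. Otherwise let $\cF$ be the bundle of Lemma~\ref{lem:bundle}, of rank $\rho\le K$, with the quotient metric from $J_n$. Write $\tilde G$ for the section of $\cF$ given by $G\in J_n$.

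Choose independent standard Gaussian vectors $G_1,\dots,G_\rho\in J_n$. At each point $p$, the $\tilde G_i(p)$ are independent standard Gaussian vectors of $\cF_p$. Let $\beta(p)$ be the norm of the inverse of the map $\CC^\rho\to\cF_p$ which they define, and let $\gamma(p)=\sum_i|G_i(f(p))|^2$. Then $\EE\gamma(p)\le\rho$, and $\EE\log^+\beta(p)$ is a finite number depending only on $\rho$. The zero divisor $Z$ of $\tilde G_1\wedge\dots\wedge\tilde G_\rho$ has degree $\deg\cF$.

Every $G\in J_n$ determines a vector $a=(a_i)$ of meromorphic functions with $\tilde G=\sum a_i\tilde G_i$. Let $\Delta\in\mathcal D_y$, and let $\Delta'$ be the concentric disc with $1-\eps$ times its radius. Let $b$ be the mean of $\log^+\beta$ over $\partial\Delta$, and let $h$ be the least nonnegative integer with
$$(1-\eps)^h\,e^{2b/\eps}\le\sqrt{\eps/\rho}.$$
Then $\EE h$ is bounded in terms of $\eps$ and $K$ alone. Let $W\subset J_n$ consist of those $G$ for which $a$ is holomorphic on $\Delta$ and vanishes to order at least $h$ at the centre. The sheaf $\cF/\sum\cO_C\tilde G_i$ has length $\deg Z|_\Delta$ on $\Delta$. Hence
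$$\codim W\le\deg Z|_\Delta+\rho h .$$

If $G\in W$ and $\|G\|\le1$, then $|a|\le\beta$ on $\partial\Delta$. The Poisson kernel of $\Delta$ is at most $2/\eps$ at points of $\Delta'$. Subharmonicity and the choice of $h$ give $|a|^2\le\eps/\rho$ on $\Delta'$. Applying $\cF\to L^n$ we get $|G\circ f|^2\le\eps\gamma/\rho$ there. Consequently
$$u\le\eps\gamma/\rho+\sum_j|E_j\circ f|^2\quad\text{on }\Delta',$$
where the $E_j$ form an orthonormal basis of the orthogonal complement of $W$ in $J_n$. We integrate, use \eqref{eq:disc} and take expectations:
$$n\int_{\Delta'}(u-\eps)\,d\nu\le(1+o(1))\big(\EE\deg Z|_\Delta+c_2\big),\qquad c_2=c_2(\eps,K).$$

Sum this over $\Delta\in\mathcal D_y$ and integrate over $y$. A point of $Z$ is counted for a set of $y$ of area at most $\pi R^2/n$. A point of $C$ lies in some $\Delta'$ for a set of $y$ of area at most $\pi(1-\eps)^2R^2/n$, with equality if it is good. Dividing by $\pi R^2d$, we find
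$$(1-\eps)^2\Big(\frac1d\int_Cu\,d\nu-3\eps\Big)\le(1+o(1))\Big(\frac{\deg\cF}{nd}+\frac{c_2(c_1+1)^2}{R^2}\Big).$$
Recall that $\deg\cF\le\dim\fc_n+Kd$. Letting $d\to\infty$, then $R\to\infty$, and then $\eps\to0$ proves the second estimate in \eqref{eq:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
We may assume $\eta<1$. Suppose that the surjectivity statement fails along a sequence with $d\to\infty$. Take $n\in[(1+\frac\eta4)k,(1+\frac\eta2)k]$ as in Proposition~\ref{prop:density}, and put $a=\codim J_n$. Since $S_n/J_n$ embeds in $B_n/\fc_n$, we have
$$a\le nd+1-\dim\fc_n\le\frac{nd}{\dim S_n}\,a+o(k^3)\le\Big(1+\frac\eta4\Big)^{-2}a+o(k^3).$$
So $a=o(k^3)$. This contradicts Lemma~\ref{lem:cubic} with $i=\lfloor\eta k/20\rfloor$.

Suppose that the injectivity statement fails along a sequence. Take $n\in[(1-\frac\eta2)k,(1-\frac\eta4)k]$ as in the proposition. Then
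$$\dim J_n\ge\dim\fc_n\ge\Big(1-\frac\eta4\Big)^{-2}\dim J_n-o(k^3),$$
so $\dim J_n=o(k^3)$. But $J_n$ contains all multiples of a nonzero form of degree at most $(1-\eta)k$, which is a contradiction.
\end{proof}

\section{Nonspeciality of some linear series on a quadric}

Fix a smooth quadric $Q\cong\P^1\times\P^1$ with affine coordinates $(u,v)$. We call the lines $u=\mathrm{const}$ \emph{vertical}. They have class $(1,0)$, and smooth curves of class $(j,1)$ are graphs of rational functions of $u$.

\begin{lemma}\label{lem:core}
Let $\Gamma\subset\P^3$ be the general projection of a curve embedded by a complete series of degree $\delta\ge\max\{2g+1,5\}$. If $\alpha,\beta\ge2$ and $(\alpha-1)(\beta-1)>2\delta$, then $\Gamma\cap Q$ imposes independent conditions on $\cO_Q(\alpha,\beta)$.
\end{lemma}

\begin{proof}
We use the notation of Section~\ref{sec:prelim}. The scheme $D=\Gamma\cap Q$ consists of $2\delta$ reduced points. Choose a minimal pair $(\alpha',\beta')\le(\alpha-2,\beta-2)$ such that a nonzero form $F$ of this bidegree vanishes on $D$. By minimality, its partial derivatives do not all vanish on $D$. The variety $\{(x,p):Q(x(p))=0\}\subset B_1^4\times C$ is irreducible, since it is fibred over $C$ in irreducible quadric cones. It follows that for general $x$ a general such $F$ has $dF\ne0$ at every point of $D$.

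Deform $x$ to $x+\tau s\xi$, with $s\in B_1$ and $\xi\in\CC^4$. A point $p\in D$ moves with velocity $s(p)\xi_p$, where $\xi_p$ is the projection of $\xi$ to $T_pQ$ along $T_p\Gamma$. For general $\xi$ all the numbers $dF(\xi_p)$ are nonzero. Since $x$ is general, $F$ deforms to forms $F+\tau F_1+\cdots$ vanishing on the moving points. Thus $F_1(p)=-s(p)\,dF(\xi_p)$ for $p\in D$.

So the restriction of $H^0(\cO_Q(\alpha',\beta'))$ to $D$ contains a nowhere vanishing multiple of $B_1|_D$. Now multiply by $S_2$. We have $S_2B_1=B_3$, and $B_3$ restricts onto $D$ because $H^1(L^3(-D))=H^1(L)=0$.
\end{proof}

\begin{lemma}\label{lem:fat}
If $\Lambda\subset H^0(\cO_Q(n,n))$ has dimension greater than $2m(n+1)$, then a general point of multiplicity $m$ imposes independent conditions on $\Lambda$.
\end{lemma}

\begin{proof}
For general $u_0$, let $U_i\subset\CC[v]$ be the space of coefficients of $(u-u_0)^i$ in the members of $\Lambda$ divisible by $(u-u_0)^i$. Then $\sum_{i=0}^n\dim U_i=\dim\Lambda$ and $\dim U_i\le n+1$. Differentiating a family of such members with respect to $u_0$ shows that $U_{i+1}\subset U_i$. The hypothesis now forces $\dim U_i\ge m$ for $i<m$. By the Wronskian criterion these spaces map onto $\CC[v]/(v-v_0)^m$ for general $v_0$. Hence $\Lambda$ maps onto $\CC[u,v]/((u-u_0)^m,(v-v_0)^m)$.
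\end{proof}

Next we construct curves on $Q$ whose nodes are independent for a given linear system.

\begin{lemma}\label{lem:nodes}
Let $k$ be large, $n+1\le2k$ and $k/4\le e\le k$. Let $\Lambda\subset H^0(\cO_Q(n,n))$ be a subspace. Let $\Theta\subset\Theta^+\subset Q$ be finite sets such that $\#\Theta\ge3k$ and the vertical line through a point of $\Theta$ contains no other point of $\Theta^+$. Let $z$ be an integer such that either
\begin{enumerate}
\item[\rm(a)] $0\le z\le\min\{k/10,\dim\Lambda\}$, or
\item[\rm(b)] $z=(b-1)(e-b)$ for an integer $b$ with $2\le b\le k/10$ and $24bk\le\dim\Lambda$.
\end{enumerate}
Then there are a nodal curve $Y\subset Q$ of degree $e$ and a set $Z$ of $z$ nodes of $Y$ with the following properties. The set $Z$ imposes independent conditions on $\Lambda$. Normalizing $Y$ at $Z$ gives a disjoint union of trees of smooth rational curves. Each tree contains exactly one point of $\Theta^+$, which belongs to $\Theta$ and is a smooth point of $Y$.
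\end{lemma}

\begin{proof}
(a) A nonzero member of $\Lambda$ vanishes on at most $n$ vertical lines. So we can successively choose $z$ distinct vertical lines through points of $\Theta$, and a general point on each, such that these points impose independent conditions. They form $Z$. Put $j=e-1-z>z+1$. Add to the lines a general graph of class $(j,1)$ through $Z$ and one further point of $\Theta$. By Lagrange interpolation it exists and avoids the rest of $\Theta^+$.

(b) Write $e=b(j+1)+l$ with $0\le l<b$. Then $j\ge1$. Choose distinct points $\theta_1,\dots,\theta_b\in\Theta$. Let $Y$ consist of general curves $Y_i\ni\theta_i$ of class $(j,1)$ and of $l$ general vertical lines. Let $Z$ consist of all nodes except those where $Y_1$ meets a vertical line. Then $\#Z=b(b-1)j+l(b-1)=z$. Only the independence of $Z$ remains to be proved, and we do this by specialization.

Take general points $P_1,\dots,P_{2j}\in Q$. With multiplicity $3b$ they have total length less than $12bk$. So they impose independent conditions on $\Lambda$, by repeated use of Lemma~\ref{lem:fat}.

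Specialize $Y_i$ to the curve through $\theta_i,P_1,\dots,P_{2j}$. These $b$ curves are smooth and distinct. Their intersection number is $2j$, so any two meet only at $P_1,\dots,P_{2j}$, and they do so transversally. Specialize all $l$ lines to the vertical line through $P_1$. The flat limit of $Z$ is then supported at $P_1,\dots,P_{2j}$.

At one of these points, let $\fm$ be the maximal ideal, $f_i$ a local equation of $Y_i$, and $f_0$ one of the vertical line. The ideal of the limit contains $F=f_1\cdots f_b$ and all $f_0^{\,l}F/f_i$ with $i\ge1$, because the corresponding products vanish on $Z$ before specialization. The $F/f_i$ generate $\fm^{b-1}$. Moreover $(f_0^{\,l},F)\supset\fm^{l+b-1}$, since no graph has a vertical tangent. So the ideal contains $\fm^{l+2b-2}\supset\fm^{3b}$. The limit therefore imposes independent conditions, and so does $Z$.
\end{proof}

\section{The proof of the Main Theorem}

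Let $C$, $L$ and $d$ be as in the Main Theorem, and put $k=\sqrt{6d}$. All estimates below are uniform in $C$ and $L$, and $k$ is assumed large.

Fix $p\in C$. For an integer $\delta\ge 2g+1$, to be chosen later, let $\Gamma\subset\P^3$ be the general projection of $C$ embedded by $L(-(d-\delta)p)$. Let $q_0\in\Gamma\setminus Q$ be the image of $p$, and let $q_1,q_2,\dots$ be general points of $Q$.

\begin{definition}[Tail]
Let $t\ge4y+5$. A \emph{tail of type $(t,y)$} is a map $\varphi:T\to\P^3$ of degree $t$ from a tree of smooth rational curves, together with $2y+1$ distinct smooth marked points of $T$. One marked point maps to $q_0$, and two map to each of $q_1,\dots,q_y$. We require that on every component the degree of $\varphi$ is at least the number of marked points.
\end{definition}

The tails with $T=\P^1$ form an irreducible family. Its general member is an immersion transversal to $Q$, and its image meets $\Gamma$ only at $q_0$. The union
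$$\Gamma_{t,y}=\Gamma\cup\varphi(\P^1)$$
has nodes at $q_0,\dots,q_y$ and no other singularities. All this follows from the usual dimension counts, since $\cO_{\P^1}(t-2y-1)$ is very ample.

Every tail is a limit of general ones. Indeed, $\varphi^*\cO(1)$ twisted down by the marked points has no $H^1$. So the sections defining $\varphi$ extend to any smoothing of the marked tree, keeping their values at the marked points.

The curve $\Gamma_{t,y}$ has degree $\delta+t$ and arithmetic genus $g+y$, and $\cO(n)$ is nonspecial on it for $n\ge1$. We put
$$\chi(n,D,y)=\binom{n+3}3-nD-1+g+y,$$
and we denote by $H(n,D,y)$ the statement
$$h^0(\cI_{\Gamma_{D-\delta,y}}(n))=\max\{\chi(n,D,y),0\}.$$
The inequality $\ge$ always holds. Let $n^*$ be the least positive integer with $\chi(n^*,d,0)\ge0$. The following result is proved in Subsection~\ref{sub:sequence}.

\begin{theorem}\label{thm:H}
Let $n\in\{n^*-1,n^*\}$. If $d$ is sufficiently large in terms of $\eps$, then $H(n,d,0)$ holds for a suitable $\delta$ with $\max\{2g+1,5\}\le\delta\le d-5$.
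\end{theorem}

\begin{proof}[Proof of the Main Theorem]
Put $t=d-\delta$. Blow up $(p,0)$ in $C\times\mathbb A^1$, with exceptional curve $E$, and let $\mathcal L=L(-tE)$. On the special fibre $C\cup E$ this bundle restricts to $L(-tp)$ and $\cO_E(t)$. So four of its sections map the special fibre onto $\Gamma_{t,0}$. They extend to the nearby fibres, since $H^1(\mathcal L|_{C\cup E})=0$. On those fibres $\mathcal L$ is $L$.

By semicontinuity and Theorem~\ref{thm:H}, a general $x\in H^0(L)^4$ satisfies
$$\dim\ker\mu_n\le\max\{\chi(n,d,0),0\}\qquad\text{for }n=n^*-1,\ n^* .$$
Thus $\mu_{n^*-1}$ is injective and $\mu_{n^*}$ is surjective. Injectivity passes to lower degrees. Surjectivity passes to higher degrees by Lemma~\ref{lem:gen}.
\end{proof}

\subsection{Specializations of tails}

The first lemma is the familiar appearance of an embedded point when two disjoint branches collide, see \cite{HH,CCG}.

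\begin{lemma}\label{lem:limit}
Let $\varphi:T\to\P^3$ be any tail of type $(t,y)$. Let $N\subset\P^3\setminus\{q_1,\dots,q_y\}$ be a finite set. Assume that each point of $N$ is the image of two smooth points of $T$ at which $\varphi$ is immersive with different tangent lines. Then $h^0(\cI_{\Gamma_{t,y}}(n))$ is at most the dimension of the space of forms of degree $n$ which vanish on $\Gamma\cup\varphi(T)$ and are singular along $N$.
\end{lemma}

\begin{proof}
Deform $\varphi$ to general tails $\varphi_\tau$, and take the limit in the Grassmannian of the spaces of forms vanishing on $\Gamma\cup\varphi_\tau(\P^1)$. A member $F=\lim F_\tau$ of the limit vanishes on $\Gamma\cup\varphi(T)$. Near a point of $N$ there are local coordinates $v_1,v_2,v_3$, depending holomorphically on $\tau$, in which the two branches are $\{v_2=v_3=0\}$ and $\{v_1=0,\ v_3=c(\tau)\}$. Here $c(0)=0$, and $c(\tau)\neq0$ for $\tau\ne0$. Since $F_\tau(0,0,0)=F_\tau(0,0,c(\tau))=0$, the derivative of $F$ in $v_3$ vanishes at the origin. The other two derivatives vanish because $F$ vanishes on both branches.
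\end{proof}

\begin{lemma}[Zig-zags]\label{lem:zigzag}
The image of a general tail of type $(t,y)$ is $O(\sqrt t)$-regular, with an absolute implied constant.
\end{lemma}

\begin{proof}
We specialize to a chain of lines $\ell_1,\dots,\ell_t$. The lines of odd index are general, subject to $q_0\in\ell_1$ and $q_i\in\ell_{4i-1}\cap\ell_{4i+1}$ for $1\le i\le y$. A line of even index is a general line meeting its neighbours. This is a tail of type $(t,y)$, and the only intersections of its lines are the prescribed ones.

The lines whose indices lie in one residue class modulo $4$ depend on independent choices. So, up to a projectivity, they form a general union of lines. By \cite{HH} such a union has maximal rank, hence is $O(\sqrt t)$-regular. By Lemma~\ref{lem:standard}(a) the whole chain is $O(\sqrt t)$-regular.

Thus for some $r=O(\sqrt t)$, the space $S_r$ maps onto the sections of $\varphi^*\cO(r)$ which agree at each pair of marked points over $q_1,\dots,q_y$. This is an open condition on tails. It makes the image of a general tail $(r+1)$-regular.
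\end{proof}

From now on $t_0=\lceil k^{19/10}\rceil$.

\begin{lemma}[Traces]\label{lem:trace}
Let $y\le k^{8/5}$ and $t\ge t_0$. For all tails $\varphi:\P^1\to\P^3$ of type $(t,y)$ in a nonempty Euclidean open set, there is a set $\Theta$ of at least $3k$ points of $\varphi(\P^1)\cap Q\setminus\{q_1,\dots,q_y\}$ with the following properties.
\begin{enumerate}
\item[\rm(i)] The vertical line through a point of $\Theta$ contains no other point of $\Gamma_{t,y}\cap Q$.
\item[\rm(ii)] Let $\Omega$ arise from the scheme $\Gamma_{t,y}\cap Q$ by deleting any subset of $\Theta$ and enlarging any of its components at $q_1,\dots,q_y$ to double points of $Q$. If $0\le\alpha,\beta\le2k$ and $(\alpha+1)(\beta+1)\ge2\delta+t_0$, then
$$h^0(\cI_{\Omega/Q}(\alpha,\beta))=\max\{(\alpha+1)(\beta+1)-\deg\Omega,\,0\}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be the image of a general tail of type $(t_1,y)$, where $t_1=4\lfloor k^{8/5}\rfloor+5$. Attach $t-t_1$ general lines meeting $R$, and let $\Theta$ consist of their intersection points with $Q$. All branches are transversal to $Q$, so (i) and (ii) amount to finitely many conditions which persist when this tail is smoothed. It therefore suffices to check them here. Property (i) is clear.

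By Lemma~\ref{lem:zigzag}, $R$ is $r$-regular with $r=O(k^{4/5})$. Let $E$ be the set $R\cap Q$, and let $2E$ be the union of the double points of $Q$ at $E$. The hypotheses in (ii) imply that $\alpha,\beta\ge2r+2$ and
$$(\alpha-2r-1)(\beta-2r-1)\ge2\delta+t_0-O(k^{9/5})>2\delta .$$
The set $E$ imposes independent conditions in degree $r$. Squaring the forms which separate its points shows that $2E$ does so in degree $2r+1$. Choose a form $G$ of degree $r$ which vanishes on $R$ and at no point of $\Gamma\cap Q$. The multiples of $G^2$ of bidegree $(\alpha,\beta)$ vanish on $2E$, and by Lemma~\ref{lem:core} they restrict onto $\Gamma\cap Q$. Hence $(\Gamma\cap Q)\cup2E$ imposes independent conditions on $\cO_Q(\alpha,\beta)$, and so do its subschemes.

It remains to see that each point of $\Theta$ imposes a new condition as long as the system is nonzero. Either point of an attached line is by itself a general point $q\in Q$. Given $q$, the other point moves on an irreducible curve which has the same image as $R$ under projection from $q$. This projection is birational on $R$, because the line joining $q$ to a general point of $R$ is a general line through that point. So the curve has degree at least $t_1>\alpha+\beta$, and no nonzero form of bidegree $(\alpha,\beta)$ vanishes on it.
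\end{proof}

We can now carry out one step of the induction. A direct computation gives
\begin{equation}\label{eq:chi}
\chi(n-2,D-e,y')-\chi(n,D,y)=e(n-2)+(y'-y)-\big((n+1)^2-2D\big).
\end{equation}

\begin{lemma}[Reduction]\label{lem:reduction}
Let $\frac45k\le n\le\frac32k$, $\frac14k\le e\le\frac34k$, $D-e\ge\delta+t_0$ and $y\le y'\le k^{8/5}$. Put $h=\chi(n,D,y)$ and $h'=\chi(n-2,D-e,y')$, and suppose that $h'\ge0$. Let $z$ satisfy condition {\rm(a)} or {\rm(b)} of Lemma~\ref{lem:nodes}, with $(h')^{2/3}$ in place of $\dim\Lambda$. Assume that either $z\ge h'-h$, or $h'=z=0$ and $h\ge-2k$. Then $H(n-2,D-e,y')$ implies $H(n,D,y)$.
\end{lemma}

\begin{proof}
Choose a general $\Gamma'=\Gamma_{D-e-\delta,y'}$ and a set $\Theta$ as in Lemma~\ref{lem:trace}. Let $\Lambda$ be the restriction of $H^0(\cI_{\Gamma'}(n-2))$ to $Q$. No component of $\Gamma'$ lies in $Q$, so Lemma~\ref{lem:standard}(b) gives
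$$\dim\Lambda=h^0(\cI_{\Gamma'}(n-2))-h^0(\cI_{\Gamma'}(n-4))\ge(h')^{2/3}.$$
Take $Y$ and $Z$ from Lemma~\ref{lem:nodes}, with $\Theta^+$ the support of $\Gamma'\cap Q$. Let $(a,b)$ be the class of $Y$, so that $a+b=e$, and let $c$ be the number of trees. Computing the arithmetic genus of $Y$ in two ways gives $z=ab-e+c$.

Attach the trees to the tail of $\Gamma'$ at their points in $\Theta$, and forget the marked points over $q_i$ for $y<i\le y'$. The result is a tail of type $(D-\delta,y)$. By Lemma~\ref{lem:limit} it suffices to bound the dimension of the space $W$ of forms of degree $n$ which vanish on $\Gamma'\cup Y$ and are singular at $Z$ and at $q_{y+1},\dots,q_{y'}$.

\emph{The residual system.} If a member of $W$ is divisible by $Q$, then the quotient vanishes on $\Gamma'\cup Z$. Such quotients form a space of dimension at most $h'-z$, and $h'-z\ge0$.

\emph{The trace system.} Restrict a member of $W$ to $Q$ and divide by the equation of $Y$. We obtain a form of bidegree $(n-a,n-b)$ which vanishes on a scheme $\Omega$ as in Lemma~\ref{lem:trace}, with
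$$\deg\Omega=2(D-e)-c+(y'-y).$$
From \eqref{eq:chi} and $z=ab-e+c$ we get
$$(n-a+1)(n-b+1)-\deg\Omega=h-h'+z\ge-2k .$$
In particular $(n-a+1)(n-b+1)\ge2\delta+2t_0-3k\ge2\delta+t_0$, so Lemma~\ref{lem:trace}(ii) applies.

Adding the two contributions, we find
$$\dim W\le h'-z+\max\{h-h'+z,0\}=\max\{h,h'-z\}.$$
Under either assumption this equals $\max\{h,0\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:H}}\label{sub:sequence}

The function $\chi(n,d,0)$ is convex in $n\ge1$ and negative at $n=1$. For $n\le2k$ it equals $\frac n6(n^2-k^2)+O(k^2)$. Hence $n^*=k+O(1)$, and
$$\chi(n^*,d,0)-\chi(n^*-1,d,0)=\tfrac13k^2+O(k).$$

If $n=n^*$, put $d_0=d$. If $n=n^*-1$, let $d_0$ be the least integer with $\chi(n,d_0,0)\le0$. In the latter case $0\le d-d_0=O(k)$, and $H(n,d_0,0)$ implies $H(n,d,0)$: attach $d-d_0$ lines to the tail and apply Lemma~\ref{lem:limit}. So in both cases we have to prove $H(n,d_0,0)$, where
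$$-2k\le\chi(n,d_0,0)\le\tfrac13k^2+O(k).$$

Fix a small $\theta>0$ with $(1-7\theta)(2+\eps)>2$, and let $m=\lfloor\theta k\rfloor$. Starting from $y_0=0$, we define integers $e_i$ and $y_{i+1}$ for $0\le i<m$, and we write
$$n_i=n-2i,\qquad d_{i+1}=d_i-e_i,\qquad h_i=\chi(n_i,d_i,y_i).$$
By \eqref{eq:chi} and division with remainder, any prescribed value of $h_{i+1}$ is attained by a unique choice of $e_i$ and $y_{i+1}$ with $0\le y_{i+1}-y_i<n_i-2$. There are three kinds of steps.

\paragraph{The first step.}
We prescribe $h_1=0$ and put $z_0=0$. By \eqref{eq:chi} we have $\frac13k-O(1)\le e_0\le\frac23k+O(1)$.

\paragraph{Steps with $i\ge1$ and $h_i^{2/3}<240k$.}
We put
$$z_i=\max\big\{1,\ \min\{\lfloor h_i^{2/3}\rfloor,\lfloor k/10\rfloor\}\big\}$$
and prescribe $h_{i+1}=h_i+z_i$.

\paragraph{Steps with $i\ge1$ and $h_i^{2/3}\ge240k$.}
We put $b_i=\lfloor h_i^{2/3}/(24k)\rfloor\ge10$ and keep $y_{i+1}=y_i$. Since $n_i-2\le\frac3{20}b_ik$, we can choose $e_i$ such that
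$$\tfrac1{10}b_ik\le h_{i+1}-h_i\le\tfrac14b_ik .$$
We put $z_i=(b_i-1)(e_i-b_i)$.

\paragraph{Size of the parameters.}
For $i\ge1$ we have
$$\max\{1,h_i^{2/3}/2500\}\le h_{i+1}-h_i\le\max\{1,h_i^{2/3}\}.$$
So there is an absolute constant $c_0>0$ with
\begin{equation}\label{eq:growth}
c_0\,i^3\le h_i\le i^3\qquad(2\le i\le m).
\end{equation}
In particular there are only $O(\sqrt k)$ steps of the second kind. Hence $y_m=O(k^{3/2})$, which is less than $k^{8/5}$.

By induction on $i\ge 1$, using \eqref{eq:chi} and $h_{i+1}-h_i\le\theta^2k^2$, we get
$$n_i=(1+O(\theta))k,\qquad d_i=\big(\tfrac16+O(\theta)\big)k^2,\qquad e_i=\big(\tfrac23+O(\theta)\big)k .$$
Here the constants are absolute, because the estimate for $d_i$ uses only $0\le e_j\le k$ for $j<i$. For small $\theta$ it follows that $n_i\ge\frac45k$, $\frac35k\le e_i\le\frac34k$ and $b_i\le k/10$.

In a step of the second kind, $z_i=h_{i+1}-h_i$ and $z_i\le\min\{k/10,h_{i+1}^{2/3}\}$. In a step of the third kind, $24b_ik\le h_{i+1}^{2/3}$ and
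$$z_i\ge\tfrac9{10}b_i\cdot\tfrac12k>h_{i+1}-h_i .$$

None of these numbers depends on $\delta$. We now choose
$$\delta=d_m-t_0 .$$
Then $\delta\ge d-\theta k^2-o(k^2)\ge(1-7\theta)d\ge2g+1$ for large $d$, by the choice of $\theta$. All hypotheses of Lemma~\ref{lem:reduction} hold at every step. It remains to prove $H(n_m,d_m,y_m)$.

\paragraph{The base case.}
We have $h_m=\frac16n_m(n_m^2-6d_m)+O(k^2)$. So \eqref{eq:growth} gives
$$n_m\ge\sqrt{6d_m}+c\,\theta^3k$$
with an absolute constant $c>0$. By Theorem~\ref{thm:asym}, the curve $\Gamma$ has regularity at most $\sqrt{6\delta}+o(k)$. By Lemma~\ref{lem:zigzag}, the image of a general tail of type $(t_0,y_m)$ has regularity $O(k^{19/20})$. Lemma~\ref{lem:standard}(a) now shows that $\Gamma_{t_0,y_m}$ is $n_m$-regular for large $k$. This gives $H(n_m,d_m,y_m)$ and completes the proof. \qed

\section{Final remarks}

We have not made the constant $d(\eps)$ explicit, and the Main Theorem does not cover the strip $2g+1\le d<(2+\eps)g$. In that strip we obtain only Theorem~\ref{thm:asym}. The margin $\eps g$ is used in one place: the line bundle left after splitting off the tail must still have degree at least $2g+1$. We expect that it can be removed.

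\begin{conjecture}
There is an absolute constant $d_*$ such that the conclusion of the Main Theorem holds whenever $d\ge\max\{2g+1,d_*\}$.
\end{conjecture}

By the argument above, it would suffice to extend Theorem~\ref{thm:asym} and Lemma~\ref{lem:core} to the bundles $L(-tp)$, where $\deg L\ge2g+1$, the point $p$ is general, and $t$ is at most a small fixed multiple of $\deg L$.

\end{document}
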